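\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\J}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\x}{\times}
\newcommand{\del}{\partial}
\newcommand{\co}{\colon\thinspace}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\loc}{\operatorname{loc}}

\begin{document}

\title[Generic maps on exotic spheres]{Multiplicity of generic maps on exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

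\begin{abstract}
We show that for every $k$ there is an exotic sphere $\Si^n$ such that each generic smooth map from $\Si^n$ to $\R^n$, or to the standard sphere $S^n$, has a fiber with more than $k$ points. The examples have dimension $n=2p^2-2p-2$, where $p$ is a large prime. For fold maps and Morin maps on these spheres we obtain the explicit lower bound $p-1$.
\end{abstract}

\maketitle

\section{Introduction}

A generic smooth map of a closed $n$-manifold to $\R^n$ has finite fibers. The problem of how small these fibers can be made belongs to Gromov's study of the topological complexity of maps \cite{Gr09, Gr10}. On the standard sphere the answer is two, which is attained by a linear projection. It is natural to ask whether some constant, independent of the dimension, works for all homotopy spheres.

Lower bounds are known to come from characteristic classes. Thom polynomials force singularities near which a generic map has many preimages. Karasev \cite{Ka} found characteristic classes which force multiple points of arbitrary continuous maps, and deduced that for $n=2^l-2$ every continuous map $\R P^n\to\R^n$ has a fiber with at least $2^{l-1}$ points; see also \cite{BK}. None of these classes survives on a homotopy sphere. Exotic spheres can be recognized by their embeddings in Euclidean spaces \cite{HLS} and by their special generic maps \cite{Sa, Wr}, and fold maps are related to the stable homotopy groups of spheres \cite{An}. In these results the allowed singularities are prescribed in advance.

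In this paper we prove that there is no such constant. No restriction is placed on the singularities of the maps.

We begin by fixing the terminology. Smooth means $C^\infty$, and spaces of smooth maps carry the $C^\infty$ topology.

\begin{defn}
The \emph{multiplicity} of a map $f$ is the supremum of the cardinalities of the fibers $f^{-1}(y)$. A smooth map $f$ on a closed manifold is \emph{generic} if it is topologically stable, that is, if every smooth map close to $f$ is obtained from $f$ by composing with homeomorphisms of the source and the target.
\end{defn}

By the Thom--Mather theorem \cite{GWPL}, generic maps form an open and dense set. The only property of a generic map that we use is that all nearby maps have the same multiplicity.

Let $p\geq 5$ be a prime and put
\[
n=2p^2-2p-2 .
\]
The $p$-component of the stable stem $\pi_n^s$ has order $p$. It is generated by Toda's element $\beta_1$ and meets the image of $J$ trivially \cite{To}. Since an element of odd order has Kervaire invariant zero, $\beta_1$ is represented by a framed homotopy sphere \cite{KM}. We write $\Si_p$ for any homotopy $n$-sphere whose framed bordism class has non-zero $p$-component. This condition does not depend on the framing. Our main result is the following.

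\begin{thm}\label{main}
For every $k$ there is a number $p_0(k)$ such that for each prime $p\geq p_0(k)$
\begin{enumerate}[\rm (1)]
\item the maps of multiplicity greater than $k$ are dense in $C^\infty(\Si_p,S^n)$, and
\item every generic map $\Si_p\to S^n$ and every generic map $\Si_p\to\R^n$ has multiplicity greater than $k$.
\end{enumerate}
\end{thm}

\begin{cor}
The least multiplicity of a generic map to the Euclidean space of the same dimension is unbounded on the set of homotopy spheres.
\end{cor}

\begin{rem}\noindent
\begin{enumerate}
\item Genericity cannot be dropped. By \cite{Sm} the manifold $\Si_p$ is a union of two disks. Extending the gluing map radially, with a radial function which is flat at the origin, gives a smooth homeomorphism $\Si_p\to S^n$. Hence there is also a smooth map $\Si_p\to\R^n$ of multiplicity two. In particular, no obstruction which applies to all continuous maps can prove Theorem~\ref{main}.
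\item The theorem holds for maps $\Si_p\to S^n$ of every degree. Thus every generic approximation of the above homeomorphism has a fiber with more than $k$ points.
\end{enumerate}
\end{rem}

We do not estimate $p_0(k)$, but for singularities of corank one the argument gives an explicit bound. Recall that a map between $n$-manifolds is a \emph{Morin map} if near each singular point it has the form
\begin{equation}\label{morin}
(x,u)\mapsto (x^{j+1}+u_1x+\dots+u_{j-1}x^{j-1},\,u),\qquad x\in\R,\ u\in\R^{n-1},
\end{equation}
and a \emph{fold map} if only $j=1$ occurs. Homotopy spheres are stably parallelizable, so they have fold maps to $\R^n$ by \cite{El}.

\begin{thm}\label{morinthm}
For each prime $p\geq5$, every Morin map from $\Si_p$ to $S^n$ or to $\R^n$ has multiplicity at least $p-1>\sqrt{n/2}-1$.
\end{thm}

Both theorems are proved by studying the space $\J$ of jets of those germs which remain at most $k$-to-one after small perturbations. A generic map of multiplicity at most $k$ on $\Si_p$ gives a map $\Si_p\to\J$. On the one hand, $\J$ has no spherical mod $p$ homology classes in large even degrees. On the other hand, the absence of large fibers allows us to recover $\beta_1$ from the jets, and this forces the class of $\Si_p$ in $H_n(\J;\F_p)$ to be non-zero.

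For the second part we use the $\Z/p$-equivariant test map for multiple points and its stabilization, as in \cite{Ka}. The passage from equivariant self-maps of spheres to stable stems by the transfer goes back to Becker--Schultz \cite{BS} and Kahn--Priddy \cite{KP}. In the first part, the reduction to isotropy groups follows an idea of Quillen \cite{Qu}.

\section{Preliminaries}

Here we collect the local and algebraic facts needed later. An integer $k\geq2$ is fixed, and homology and cohomology have coefficients in $\F_p$ unless stated otherwise.

\begin{defn}
A smooth germ $g\co(\R^N,0)\to\R^N$ is \emph{$k$-bounded} if there do not exist smooth maps $g_i$, converging to $g$ on a fixed ball around $0$, and sets $Z_i$ of $k+1$ points, converging to $0$, such that $g_i$ is constant on $Z_i$.
\end{defn}

This property does not depend on the coordinates in the source and the target. Let $\mathrm{Pol}_N$ be the vector space of polynomial maps $P\co\R^N\to\R^N$ of degree at most $k$ with $P(0)=0$. Let $\J_N\subset \mathrm{Pol}_N$ consist of those with $k$-bounded germ at $0$. We write $j^kg\in\mathrm{Pol}_N$ for the Taylor polynomial of $g-g(0)$.

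\begin{lem}[Passing to jets]\label{jets}\noindent
\begin{enumerate}[\rm (1)]
\item A germ $g$ is $k$-bounded if and only if $j^kg\in\J_N$. The set $\J_N$ is open in $\mathrm{Pol}_N$.
\item Let $g_s$ be a continuous family of smooth maps on a ball around $0$, where $s$ runs over a compact metric space. If all their germs at $0$ are $k$-bounded, then on some smaller ball all $g_s$ have multiplicity at most $k$.
\end{enumerate}
\end{lem}
\begin{proof}
For a tuple $Z=(z_0,\dots,z_k)$ in a ball, the Kergin interpolant
\[
K(g,Z)(z)=\sum_{j=0}^k\int_{\Delta^j}D^jg\Big(z_0+\sum_{i=1}^js_i(z_i-z_0)\Big)(z-z_0,\dots,z-z_{j-1})\,ds
\]
is a polynomial map of degree at most $k$ which agrees with $g$ on $Z$ \cite{Ke, MiMi}. It is continuous in $(g,Z)$, and for $Z=(0,\dots,0)$ it is the Taylor polynomial of $g$.

If $g_i\to g$ and $g_i$ is constant on $Z_i\to0$, then the maps $K(g_i,Z_i)$, with their constant terms removed, are constant on $Z_i$ and converge to $j^kg$. Conversely, if $P_i\to j^kg$ in $\mathrm{Pol}_N$ and $P_i$ is constant on $Z_i\to0$, then $g-K(g,Z_i)+P_i+g(0)$ is constant on $Z_i$ and converges to $g$. So $g$ fails to be $k$-bounded exactly when such $P_i$ and $Z_i$ exist. This is a closed condition on $j^kg$, which proves (1).

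If (2) were false, then we could find $s_i\to s$ and sets $Z_i\to 0$ of $k+1$ points with $g_{s_i}$ constant on $Z_i$. Then $g_s$ would not be $k$-bounded.
\end{proof}

\begin{lem}[Removing parameters]\label{param}
A germ of the form $g(x,u)=(h(x,u),u)$ is $k$-bounded if and only if $h(\cdot,0)$ is $k$-bounded.
\end{lem}
\begin{proof}
If $h_i\to h(\cdot,0)$ and $h_i$ is constant on $Z_i$, then $(h(x,u)-h(x,0)+h_i(x),u)$ converges to $g$ and is constant on $Z_i\x\{0\}$.

Conversely, suppose that $g_i=(a_i,b_i)\to g$ is constant on $Z_i\to0$. The maps $\psi_i(x,u)=(x,b_i(x,u))$ converge to the identity. On a smaller ball we therefore have $g_i\circ\psi_i^{-1}=(h_i(x,u),u)$ with $h_i\to h$. The set $\psi_i(Z_i)$ lies in a slice $u=u_i$, where $u_i\to0$. The maps $h_i(\cdot,u_i)$ show that $h(\cdot,0)$ is not $k$-bounded.
\end{proof}

In particular $P\mapsto P\x\id_\R$ embeds $\J_N$ in $\J_{N+1}$. We put $\J=\bigcup_N\J_N$, so that $H_*(\J)$ is the direct limit of the groups $H_*(\J_N)$. Let $D_c\subset\J_c$ be the set of elements with zero linear part. It is an open subset of a vector space, and $D_0$ is a point.

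\begin{lem}[Restricting degenerate jets]\label{degen}\noindent
\begin{enumerate}[\rm (1)]
\item If $c\geq k$, then $D_c$ is empty.
\item Suppose that $P\in D_c$ is equivariant for orthogonal representations $V'$ and $V''$ of the circle on the source and the target. If $V'\cong V''$, then these representations are trivial.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $P\in \mathrm{Pol}_c$ has zero linear part. The linear map $L_\delta$ with $L_\delta(\delta e_i)=P(\delta e_i)$ for all $i$ has norm $O(\delta)$. The map $P-L_\delta$ vanishes at $0,\delta e_1,\dots,\delta e_k$, so $P$ is not $k$-bounded.

(2) Suppose not. Identify both representations with $V_0\oplus V_1\oplus\dots\oplus V_w$, where $V_0$ is trivial, $z\in S^1$ acts on the complex vector space $V_j$ by $z^j$ for $j>0$, and $V_w\neq0$ with $w>0$. Take a unit vector $v\in V_w$. The vector $P(\delta v)$ is fixed by the $w$-th roots of unity. Hence $P(\delta v)=a_\delta+b_\delta$ with $a_\delta\in V_0$ and $b_\delta\in V_w$, and $|b_\delta|=O(\delta^2)$. There is an equivariant linear map $L_\delta$ of norm $O(\delta)$ with $L_\delta(\delta v)=b_\delta$. Now $P-L_\delta$ sends the whole orbit of $\delta v$ to $a_\delta$, so $P$ is not $k$-bounded.
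\end{proof}

Next, let $G=\Z/p$ act on $\R^p$ by cyclic permutations, and let $\rho\subset\R^p$ be the subspace of vectors with coordinate sum zero. It is a sum of $(p-1)/2$ invariant planes, and $G$ acts freely on $\rho-\{0\}$. Fix an invariant subspace $U\subset\rho$ of dimension $p-3$. Let $\mathcal P\subset\R^{p\x p}$ be the $G$-space of non-zero pseudometrics on the set $\Z/p$. A pseudometric partitions $\Z/p$ into classes of points at distance zero. Let $\mathcal P_j$ be the set of pseudometrics with exactly $j$ classes. The following is a form of the subadditivity of the Schwarz genus \cite{Sc}.

\begin{lem}[Marking repetitions]\label{mark}
If $k\leq p-2$, then there is a continuous $G$-map $\omega\co\mathcal P\to U$ which has no zero on $\mathcal P_2\cup\dots\cup\mathcal P_k$.
\end{lem}
\begin{proof}
Let $2\leq j\leq k$. Since $p$ is prime, $G$ acts freely on the partitions of $\Z/p$ into $j$ classes. The partition is locally constant on $\mathcal P_j$, because a nearby pseudometric can only refine it. So $\mathcal P_j$ is the disjoint union of the translates of a relatively open set $A_j$. Put
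\[
\varphi_j(\delta)=\max\{0,\ \operatorname{dist}(\delta,\mathcal P_j-A_j)-\operatorname{dist}(\delta,A_j)\}.
\]
For $\delta\in\mathcal P$, at most one of the numbers $\varphi_j(g^{-1}\delta)$, $g\in G$, is positive, and exactly one is positive if $\delta\in\mathcal P_j$. As $k-1\leq\dim U$, we can choose $v_2,\dots,v_k\in U$ in general position, so that $g_2v_2,\dots,g_kv_k$ are linearly independent for all $g_2,\dots,g_k\in G$. Then $\omega(\delta)=\sum_{j,g}\varphi_j(g^{-1}\delta)\,gv_j$ has the required property.
\end{proof}

The Pontryagin ring $\La=H_*(SO)$ is an exterior algebra on primitive generators $\del_i$ of degree $4i-1$, $i\geq1$. For an integer $b$ we write $\La=\La_{\leq b}\otimes\La_{>b}$, where the two factors are generated by the $\del_i$ of degree at most $b$ and greater than $b$, respectively. Note that $\La_{\leq b}$ vanishes above degree $b^2/2$. A non-negatively graded $\La$-module is \emph{$b$-presented} if it has a presentation with all generators and relations in degrees at most $b$. Their number may be infinite.

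\begin{lem}[Bounding presentations]\label{modules}\noindent
\begin{enumerate}[\rm (1)]
\item The class of $b$-presented modules is closed under extensions, direct summands, and quotients by submodules generated in degrees at most $b$.
\item The kernel and the cokernel of a homomorphism of degree at most $0$ between $b$-presented modules are free over $\La_{>b}$ on generators of degree at most $b+b^2/2$. They are $(2b+b^2)$-presented.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate. A $b$-presented module $A$ has the form $\La\otimes_{\La_{\leq b}}A'$, where $A'$ is the $\La_{\leq b}$-submodule generated by the elements of degree at most $b$. The module $A'$ vanishes above degree $b+b^2/2$. A homomorphism $A\to B$ as in (2) maps $A'$ to $B'$. Since $\La$ is free over $\La_{\leq b}$, its kernel and cokernel are induced from those of $A'\to B'$. Finally, a $\La_{\leq b}$-module vanishing above degree $d$ is presented in degrees at most $d+b$, by a vector space basis and the table of the action of the $\del_i$.
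\end{proof}

\begin{lem}[Excluding spherical classes]\label{spherical}
Let $Y$ be an $SO$-space and let $n>0$ be even. Suppose that for some $b$ the module $H_*(Y)$ is free over $\La_{>b}$ on generators of degree less than $n$. Then every map $S^n\to Y$ is zero on $H_n$.
\end{lem}
\begin{proof}
The hypothesis passes to direct summands, so we may assume that $Y$ is path connected. We consider only those $\del_i$ which lie in $\La_{>b}$. Being primitive, they act on $H^*(Y)$ as anticommuting derivations of odd degree. Their common kernel $A$ is dual to the space of free generators of $H_*(Y)$, so it vanishes in degrees at least $n$.

The class of a point is one of the free generators. Take the monomial basis of $H_*(Y)$, and let $y_i$ be the functional dual to the basis element $\del_i[\mathrm{pt}]$. With a suitable sign we have $\del_iy_i=1$, and $\del_jy_i=0$ for $j\neq i$. For homogeneous $a\in H^*(Y)$ write
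\[
a=y_i\,\del_ia+(a-y_i\,\del_ia).
\]
Both $\del_ia$ and $a-y_i\del_ia$ are annihilated by $\del_i$, and by each $\del_j$ which annihilates $a$. By induction on the finite number of indices $i$ with $\del_ia\neq0$, the ring $H^*(Y)$ is generated by $A$ and the $y_i$. Hence $H^n(Y)$ lies in the ideal generated by the $y_i$. These classes have odd degree, so they pull back to zero on $S^n$.
\end{proof}

Finally, we recall that $\beta_1$ is detected in homology. We denote the $p$-local sphere spectrum by $\bS_{(p)}$.

\begin{lem}[Detecting $\beta_1$]\label{beta}
For $n=2p^2-2p-2$, every essential map $S^n\to\Omega^\infty\bS_{(p)}$ is non-zero on $H_n$.
\end{lem}
\begin{proof}
Each component of the target is equivalent to $SG_{(p)}$. By Sullivan's splitting \cite[Chapter~5]{MaMi}, this space is a product $J_p\x\operatorname{cok}J_p$, where the homotopy groups of the factors are the $p$-components of the image and the cokernel of $J$. By \cite{To}, the first non-zero group of the cokernel is $(\pi_n^s)_{(p)}=\Z/p$. The claim follows from the Hurewicz theorem for $\operatorname{cok}J_p$.
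\end{proof}

\section{Proof of the results}

From now on $p\geq5$ and $n=2p^2-2p-2$.

\subsection{The homology of the space of $k$-bounded jets}

The group $SO$ acts on $\J$ by composition in the target, so $H_*(\J)$ is a $\La$-module. Let $\J^c$ and $\J^{\leq c}$ denote the sets of jets whose linear part has corank equal to $c$ and at most $c$, respectively.

\begin{prop}\label{zero}\noindent
\begin{enumerate}[\rm (1)]
\item If $p$ is large enough in terms of $k$, then every map $S^n\to\J$ is zero on $H_n$.
\item If $k\leq p-2$, then every map $S^n\to\J^{\leq1}$ is zero on $H_n$.
\end{enumerate}
\end{prop}

\begin{proof}
We assume that $p>k$. Let us say that a $\La$-module depending on $p$ is \emph{uniformly presented} if it is $b$-presented for all large $p$, with $b$ independent of $p$. We show in four steps that $H_*(\J)$ has this property.

\subsection*{Step 1}
We first describe the strata. Write $\R^N=\R^c\x\R^{N-c}$ with coordinates $(x,u)$, and put
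\[
E_N=\big(O(N)\x O(N)\big)/O(N-c),\qquad K=O(c)\x O(c),
\]
where $O(N-c)$ is embedded diagonally. The group $K$ acts freely on $E_N$ from the right, and it acts on $D_c$ through the target and the source. We claim that
\begin{equation}\label{stratum}
E_N\x_KD_c\to\J_N^c,\qquad [A,B,P]\mapsto A\circ(P\x\id)\circ B^{-1},
\end{equation}
is a homotopy equivalence.

Taking the linear part maps $\J_N^c$ equivariantly onto the homogeneous $GL_N\x GL_N$-space of matrices of corank $c$, so this map is a fiber bundle. By polar decomposition its base deformation retracts to $E_N/K$. An element of the fiber over $0\oplus\id$ has the form $(a(x,u),u+b(x,u))$, with $a$ and $b$ of order at least two. Composing it with the inverse of $(x,u+b(x,u))$ gives a germ $(h(x,u),u)$, and $(a,b)\mapsto(j^kh,b)$ is a homeomorphism of the space of all such pairs. By Lemmas~\ref{jets} and \ref{param}, the condition of $k$-boundedness becomes $j^kh(\cdot,0)\in D_c$. So the fiber is the product of $D_c$ and a vector space, and the claim follows.

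The map \eqref{stratum} commutes with the action of $SO(N)$ and with stabilization in $N$. The submanifold $\J_N^c$ is closed in $\J_N^{\leq c}$ and has normal bundle $\operatorname{Hom}(\ker,\operatorname{coker})$ of rank $c^2$. This bundle is unchanged by stabilization. Hence we have a Thom isomorphism of $\La$-modules
\begin{equation}\label{thom}
H_*(\J^{\leq c},\J^{\leq c-1})\cong H_{*-c^2}(\J^c;o),
\end{equation}
where $o$ is the orientation system of the normal bundle.

Let $T\subset K$ be a maximal torus, and put $X_N=E_N\x_TD_c$ and $X=\bigcup_NX_N$. The system $o$ becomes trivial on $X_N$. For $c<k$ the Euler characteristic of $K/T$ is prime to $p$. By the transfer \cite{BG} and its naturality, $H_*(\J^c;o)$ is a direct summand of the $\La$-module $H_*(X)$.

\subsection*{Step 2}
We show that there is a number $\ell$, independent of $p$ and $N$, such that for large $p$ every $t\in H^2(BT)$ satisfies $t^\ell=0$ in $H^*(X_N)$.

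Let $V'$ and $V''$ be the representations of $T$ on the source and the target $\R^c$. Their total Pontryagin classes have the form $\prod_i(1+\alpha_i'^2)$ and $\prod_i(1+\alpha_i''^2)$, where $1\leq i\leq\lfloor c/2\rfloor$ and $\alpha_i',\alpha_i''$ are the weights. Let $I$ be the ideal generated by the homogeneous components of the difference of these two products. The bundles on $X_N$ associated to $V'$ and $V''$ are the kernel and the cokernel of an endomorphism of a trivial bundle. So they are stably isomorphic, and $I$ maps to zero in $H^*(X_N)$.

Since $D_c$ lies in a representation of $T$, it has finitely many isotropy groups $H$. Fix one, and denote its identity component by $H^0$. We claim that $I$ has no zero other than the origin on the complexified Lie algebra of $H$. Indeed, a zero satisfies a system of equations $\alpha_i'=\pm\alpha''_{\sigma(i)}$ for some permutation $\sigma$ and some signs. These are linear equations with integer coefficients, so a non-zero complex solution gives a non-zero rational one. We would get a circle in $H$ on which $V'\cong V''$. As $T$ acts faithfully on $V'\oplus V''$, this contradicts Lemma~\ref{degen}(2).

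By the Nullstellensatz, there is an $\ell_0$ such that the image of $I$ contains $H^{2\ell_0}(BH^0;\mathbb Q)$ for each $H$. The same is then true mod $p$ for large $p$. Moreover, for large $p$ we have $H^*(BH)=H^*(BH^0)$, and $H^*(BT)$ maps onto this ring. Thus for each $H$ there is a homogeneous element $q_H\in t^{\ell_0}+I$ which vanishes on $BH$.

The product $q$ of these elements vanishes in the equivariant cohomology of each orbit of $D_c$. The manifold $D_c$ is a $T$-CW complex \cite{Il} of dimension at most $d=\dim D_c$. By induction over the skeleta, $q^{d+1}=0$ in $H_T^*(D_c)$. The map $H^*(BT)\to H^*(X_N)$ factors through $H_T^*(D_c)$ and annihilates $I$. So we can take $\ell=\ell_0\nu(d+1)$, where $\nu$ is the number of isotropy groups.

\subsection*{Step 3}
Now we show that $H_*(X)$ is uniformly presented. Write $T=(S^1)^r$, let it act on $Y=(S^{2\ell-1})^r$ in the standard way, and consider the bundle
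\[
X_N'=(E_N\x D_c\x Y)/T\to(D_c\x Y)/T .
\]
Its base is a manifold independent of $p$ and $N$, and $SO(N)$ acts along the fibers $E_N$. The space $E_N$ is a principal $O(N)$-bundle over the $(N-c-1)$-connected Stiefel manifold $O(N)/O(N-c)$. In the limit its homology is therefore $H_*(O)$, which is free over $\La$ on two generators of degree $0$.

The structure group $T$ is connected. So in the limit the Serre spectral sequence is a spectral sequence of $\La$-modules with $E^2_{a,*}=H_a((D_c\x Y)/T)\otimes H_*(O)$. The number of its non-zero columns is bounded independently of $p$. Applying Lemma~\ref{modules} a bounded number of times, we see that the homology of $X'=\bigcup_NX_N'$ is uniformly presented.

The projection $X'\to X$ is a composition of $r$ equivariant bundles with fiber $S^{2\ell-1}$, whose mod $p$ Euler classes vanish by Step~2. For each of them the Gysin sequence is a short exact sequence of $\La$-modules
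\[
0\to H_{*-2\ell+1}(\text{base})\to H_*(\text{total space})\to H_*(\text{base})\to0 .
\]
If the middle term is $b$-presented, then the right term is generated in degrees at most $b$. So the left term is generated in degrees at most $b+2\ell$, and the right term is $(b+2\ell)$-presented. After $r$ such steps we reach $H_*(X)$.

\subsection*{Step 4}
By Steps 1 and 3 the modules \eqref{thom} are uniformly presented. By Lemma~\ref{degen}(1) we have $\J=\J^{\leq k-1}$. The long exact sequences of the pairs and Lemma~\ref{modules} show that $H_*(\J)$ is $b$-presented for large $p$, with $b$ depending only on $k$. So it is free over $\La_{>b}$ on generators of degree at most $b+b^2/2$. This is less than $n$ for large $p$, and Lemma~\ref{spherical} gives (1).

For $c\leq1$ the torus $T$ is trivial and $X_N=E_N\x D_c$, so Steps 2 and 3 are not needed. Since $\dim D_1=k-1$, Step~1 shows that $H_*(\J^0)$ and $H_*(\J^{\leq1},\J^0)$ are $k$-presented. The module $H_*(\J^{\leq1})$ is an extension formed from the kernel and the cokernel of the connecting homomorphism between them. By Lemma~\ref{modules}(2) it is free over $\La_{>k}$ on generators of degree at most $k+k^2/2$. This is less than $n$ when $k\leq p-2$, and Lemma~\ref{spherical} gives (2).
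\end{proof}

\subsection{The jets of a map on $\Si_p$}

Put $\Si=\Si_p$. For large $m$, identify $M=\Si\x\R^m$ with a tubular neighborhood of a framed embedding $\Si\subset\R^N$, where $N=n+m$. When $m$ is increased we take products with $\R$. For a map $h\co\Si\to S^n\subset\R^{n+1}$ define
\[
\hat h\co M\to\R^N,\qquad \hat h(x,y)=(\exp(y_1)h(x),y_2,\dots,y_m).
\]
Let $f\co\Si\to S^n$ be a smooth map all of whose germs are $k$-bounded. The germs of $\hat f$ are equivalent to those of $f\x\id$, so they are $k$-bounded by Lemma~\ref{param}. We obtain the \emph{jet map}
\[
\gamma_f\co\Si\to\J_N,\qquad \gamma_f(x)=j^k\big(\hat f(x+\cdot)\big),
\]
where the addition is that of $\R^N\supset M$. It is compatible with increasing $m$.

\begin{prop}\label{nonzero}
Suppose that $k\leq p-2$. Let $f\co\Si_p\to S^n$ be a smooth map of multiplicity at most $k$, all of whose germs are $k$-bounded. Then $\gamma_f\co\Si_p\to\J$ is non-zero on $H_n$.
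\end{prop}

\begin{proof}
For each large $N$ we construct a map $\J_N\to\Omega^\infty\bS_{(p)}$ whose composition with $\gamma_f$ is essential. By Lemma~\ref{beta} this proves the statement. Fix a homeomorphism $e\co\Si\to S^n$.

\subsection*{Step 1}
We start by defining the test maps. For a metric space $Z$ let $C(Z)$ be the complement of the diagonal $\{z_1=\dots=z_p\}$ in $Z^p$. The group $G$ acts freely on it, and the mutual distances of the entries define a $G$-map $\delta\co C(Z)\to\mathcal P$. For a continuous map $g\co Z\to\R^d$ let
\[
\bar g\co C(Z)\to\R^d\otimes\rho
\]
send a tuple $z$ to $(g(z_1),\dots,g(z_p))$ with the mean value subtracted from each entry.

Suppose that $g$ has multiplicity at most $k$. If $\bar g(z)=0$, then the entries of $z$ lie in one fiber, so $\delta(z)\in\mathcal P_2\cup\dots\cup\mathcal P_k$. By Lemma~\ref{mark} we get a $G$-map
\[
\Phi_g=(\bar g,\omega\circ\delta)\co C(Z)\to\big((\R^d\otimes\rho)\oplus U\big)-\{0\}.
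\]
Its $G$-homotopy class does not change if we deform $g$ through maps of multiplicity at most $k$. It does not depend on the choice of a metric inducing the topology of $Z$, since two metrics can be interpolated linearly. If $g$ is injective, then $\Phi_g\simeq(\bar g,0)$.

\subsection*{Step 2}
Next we compare $f$ with $e$. Regarding both as maps to $\R^{n+1}$, we claim that $\Phi_f$ and $\Phi_e$ are $G$-homotopic.

Let $\Delta\subset\Si^p$ be the diagonal. For an equivariant triangulation, the chain complex of $(\Si^p,\Delta)$ consists of free $\Z[G]$-modules, and it has no homology below degree $n$. It therefore has no homology below degree $n$ after tensoring over $\Z[G]$ with any module $A$. By Poincar\'e--Lefschetz duality, $H^j(C(\Si)/G;A)=0$ for $j>np-n$. The target of $\Phi_f$ and $\Phi_e$ is equivalent to a sphere of dimension greater than $n(p-1)$. So all obstructions to a $G$-homotopy vanish.

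Now let $h$ be $f$ or $e$, and give $M=\Si\x\R^m$ a product metric. Write the points of $C(M)$ as $(x,y)$ with $x\in\Si^p$ and $y\in(\R^m)^p$, and let $\bar y$ be the projection of $y$ to $\R^m\otimes\rho$. The linear homotopy joins $\Phi_{h\x\id}$ to
\[
(x,y)\mapsto\Big(\operatorname{diam}(x)\,\frac{\Phi_h(x)}{|\Phi_h(x)|},\ \bar y\Big),
\]
where the first entry is understood to be zero for $x\in\Delta$. This homotopy has no zeros, because for $\bar y=0$ its two ends are positive multiples of each other. It follows that $\Phi_{f\x\id}\simeq\Phi_{e\x\id}$.

Furthermore, for $0\leq s\leq1$ the maps
\[
M\to\R^{N+1},\qquad(x,y)\mapsto(\exp(sy_1)h(x),y_2,\dots,y_m,(1-s)y_1),
\]
all have the same multiplicity as $h$. They join $h\x\id$, with its coordinates permuted, to $(\hat h,0)$. Put
\[
V=\R^N\otimes\rho,\qquad W=\rho\oplus U .
\]
For a map $g$ to $\R^N$ of multiplicity at most $k$ write $\Psi_g=\Phi_{(g,0)}$. It takes values in $(V\oplus W)-\{0\}$. Let $\Psi_0\co C(M)\to V-\{0\}$ be the map $\bar g$ for the injective map $g=\hat e$. We have proved that
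\begin{equation}\label{global}
\Psi_{\hat f}\simeq\Psi_{\hat e}\simeq(\Psi_0,0)
\end{equation}
as $G$-maps on $C(M)$.

\subsection*{Step 3}
We restrict \eqref{global} to tuples of nearby points. From here on $M$ carries the metric of $\R^N$. Let $\cM$ and $\cM_0\subset\cM$ be the spaces of $G$-maps from the unit sphere $S(V)$ to $(V\oplus W)-\{0\}$ and to $V-\{0\}$, respectively. The elements of $S(V)$ are non-constant tuples $v=(v_1,\dots,v_p)$ in $\R^N$. For small $\varepsilon>0$, a $G$-map $\Psi\co C(M)\to(V\oplus W)-\{0\}$ defines
\[
\loc(\Psi)\co\Si\to\cM,\qquad\loc(\Psi)(x)(v)=\Psi(x+\varepsilon v_1,\dots,x+\varepsilon v_p).
\]

By Lemma~\ref{jets} and a partition of unity, there is a continuous function $r\co\J_N\to(0,\infty)$ such that each $P$ has multiplicity at most $k$ on the closed ball of radius $r(P)$. Define
\[
\lambda\co\J_N\to\cM,\qquad\lambda(P)(v)=\Psi_P(r(P)v).
\]
The linear homotopy from $\hat f(x+\cdot)-\hat f(x)$ to $\gamma_f(x)$ does not change the $k$-jet at $0$. By Lemma~\ref{jets}, all maps in this homotopy, for all $x\in\Si$, have multiplicity at most $k$ on one ball around $0$. After rescaling the radii we get $\loc(\Psi_{\hat f})\simeq\lambda\circ\gamma_f$. Together with \eqref{global}, this shows that $\lambda\circ\gamma_f$ is homotopic in $\cM$ to
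\[
\chi=\loc(\Psi_0)\co\Si\to\cM_0 .
\]

\subsection*{Step 4}
We now construct a map from $\cM$ to $\Omega^\infty\bS_{(p)}$. For a based $G$-space $Y$ let $F(Y)$ be the fixed point spectrum of its genuine equivariant suspension spectrum. Extending a map on $S(V)$ radially gives a based $G$-map between one-point compactifications. In this way we obtain maps
\[
\cM_0\to\Omega^\infty F(S^0),\qquad\cM\to\Omega^\infty F(S^W),
\]
compatible with the inclusions $\cM_0\subset\cM$ and $S^0\subset S^W$.

We use the Adams isomorphism and the tom Dieck splitting \cite[II.7, V.11]{LMS}. As $G$ acts freely on $S(W)$, they give a cofiber sequence and an equivalence
\[
\Si^\infty(S(W)/G)_+\to F(S^0)\to F(S^W),\qquad F(S^0)\simeq\Si^\infty BG_+\vee\bS .
\]
The first arrow is induced by the classifying map $S(W)/G\to BG$. On the summand $\Si^\infty BG_+$, the map $\res\co F(S^0)\to\bS$ forgetting the action is the transfer, which has degree $p$ on the $0$-cell. Let $\sigma\co F(S^0)\to\bS$ be induced by $BG\to\mathrm{pt}$ on the first summand and be zero on the second.

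The composition of $\res-p\sigma$ with the first arrow has degree zero on the $0$-cell. The lens space $S(W)/G$ is connected and has dimension $2p-5$, while $(\pi_i^s)_{(p)}=0$ for $0<i<2p-3$. So this composition is $p$-locally null-homotopic, and $\res-p\sigma$ extends to a map $F(S^W)\to\bS_{(p)}$. Let
\[
\theta\co\cM\to\Omega^\infty\bS_{(p)}
\]
be the resulting map. Since $p$ annihilates $(\pi_n^s)_{(p)}$, the class of $\theta\circ\lambda\circ\gamma_f\simeq\theta\circ\chi$ in this group equals the class of $\res\circ\chi$. It remains to see that the latter is non-zero.

\subsection*{Step 5}
The open topological embedding $\hat e$ defines a family of maps
\[
S^{N-1}\to\R^N-\{0\},\qquad w\mapsto\hat e(x+\varepsilon w)-\hat e(x),
\]
of degree $\pm1$, parametrized by $x\in\Si$. It represents a unit
\[
\eta=\pm1+\eta'\in\pi_s^0(\Si_+)=\Z\oplus\pi_n^s .
\]
Forget the action of $G$, and identify $V$ with $(\R^N)^{p-1}$ by the coordinates $w_i=v_i-v_p$. Translating the tuple $v$ until $v_p=0$ deforms $\chi(x)$, continuously in $x$, to
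\[
(w_1,\dots,w_{p-1})\mapsto\big(\hat e(x+\varepsilon w_i)-\hat e(x)\big)_{i=1}^{p-1}.
\]
Therefore $\res\circ\chi$ represents $\eta^{p-1}=1\pm(p-1)\eta'$, and we have to show that the $p$-component of $\eta'$ is non-zero.

This is the usual comparison of two normal invariants. Let $M^+=\Si_+\wedge S^m$ be the one-point compactification of $M$. Let $\kappa,\kappa_e\co S^N\to M^+$ be the collapse maps of the inclusion $M\subset\R^N$ and of $\hat e$. Atiyah duality \cite{At} identifies the group of stable maps $S^N\to M^+$ with $\pi_s^0(\Si_+)$: one composes with the family of collapses of $M^+$ onto the $\varepsilon$-balls around the points $x\in\Si$. Under this isomorphism $\kappa$ corresponds to $1$. The map $\kappa_e$ corresponds to the family of collapse maps of the embeddings $w\mapsto\hat e(x+\varepsilon w)$ of the unit ball, which is $\eta^{-1}$.

If the $p$-component of $\eta'$ were zero, then $\kappa_e=\pm\kappa$ as $p$-local stable maps. Compose both with the projection $M^+\to S^m$. From $\kappa$ we get the framed bordism class of $\Si$. From $\kappa_e$ we get the class of the round sphere $S^n\subset\R^{n+1}\subset\R^N$ with its standard framing, which is zero. This contradicts the definition of $\Si_p$, and the proposition is proved.
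\end{proof}

\subsection{Estimates for the multiplicity}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $k\geq2$. Choose $p_0(k)\geq k+3$ so that Proposition~\ref{zero}(1) holds for all $p\geq p_0(k)$. If (1) fails, then some $f\co\Si_p\to S^n$ has a neighborhood consisting of maps of multiplicity at most $k$. All germs of $f$ are $k$-bounded, since a sequence of local perturbations converging to a germ of $f$ can be extended by a fixed cut-off function to a sequence converging to $f$. So the jet map $\gamma_f$ is defined. It is non-zero on $H_n$ by Proposition~\ref{nonzero}. As $\Si_p$ is homeomorphic to $S^n$, this contradicts Proposition~\ref{zero}(1).

The multiplicity is constant near a generic map, and $C^\infty(\Si_p,\R^n)$ is an open subset of $C^\infty(\Si_p,S^n)$. Hence (2) follows from (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{morinthm}]
It suffices to treat the target $S^n$. Put $k=p-2$, and suppose that $f$ is a Morin map of multiplicity at most $k$. The normal form \eqref{morin} has fibers with $j+1$ points in every neighborhood of the origin, so $j+1\leq k$ at each singular point of $f$. By Rolle's theorem the germ $x^{j+1}$ is then $k$-bounded. Thus all germs of $f$ are $k$-bounded by Lemma~\ref{param}. The jet map $\gamma_f$ takes values in $\J^{\leq1}$, so it is zero on $H_n$ by Proposition~\ref{zero}(2). This contradicts Proposition~\ref{nonzero}.
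\end{proof}

\begin{rem}
The germs of a fold map on $\Si_p$ are all $2$-bounded, so the large fibers are not caused by any single singularity. The bound on whole fibers enters the proof in Step~2 of Proposition~\ref{nonzero}, where the test map has to be defined on all of $C(\Si_p)$.
\end{rem}

\end{document}
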